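\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\real}{\mathbb{R}}
\newcommand{\lap}{\Delta}
\newcommand{\dop}{\mathcal{D}}
\newcommand{\tL}{\widetilde L}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Ricci flow through pinched discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth Ricci flows starting from doubly warped products $ds^2+\psi^2g_F+\phi^2g_{S^q}$ in which $S^q$ is pinched off at one end. No asymptotic profile and no derivative bounds are needed at that end. It is enough that $\phi$ is monotone and that $\psi/\phi$ exceeds the ratio which makes the fiber Einstein. At that ratio the answer for $F=S^p$ depends on the dimension. If $p+q\le 8$ the singularity heals in two different ways, while for all but finitely many $(p,q)$ it cannot heal through doubly warped products with bounded gradients.

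We also construct the flow into a pinched disc conjectured by Carson, with its final-time profile. This gives Ricci flows which change $S^{p+1}\times S^q$ into $S^{p+q+1}$ by passing through one singular point.
\end{abstract}
\maketitle

\subsection{Description of the flow}
Consider a warped product of $S^q$, $q\ge2$, over a nearly flat disc $D^{p+1}$, where the sphere over the center is much smaller than those over the boundary. Under Ricci flow the central sphere should collapse first, in a singularity modeled on $\real^{p+1}\times S^q$. An $S^p$ should then grow out of the singular point, so that $D^{p+1}\times S^q$ is replaced by $S^p\times D^{q+1}$.

Carson \cite{C1} made this picture precise. He calculated formally that the metric at the singular time should be $ds^2+\psi^2g_{S^p}+\phi^2g_{S^q}$ with
\begin{equation}\label{profile}
\psi\sim s,\qquad \phi\sim \frac{ks}{\sqrt{|\log s|}},\qquad \phi_s\sim\frac{k}{\sqrt{|\log s|}}\qquad\text{as }s\searrow0 .
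\end{equation}
His main theorem restarts Ricci flow from such a metric, provided $|\phi_s|,|\psi_s|\le1$ and the curvature and its derivatives are bounded away from $s=0$. He conjectured that metrics of this kind are reached by smooth flows.

Here we replace \eqref{profile} and the gradient bounds by one inequality between $\psi$ and $\phi$, and we study what happens when it is an equality. We also construct smooth flows which end in \eqref{profile}.

\subsection{Earlier forward evolutions}
Angenent, Caputo, and Knopf \cite{ACK} continued Ricci flow past the rotationally symmetric neckpinches analyzed in \cite{AK}. Rotationally symmetric flows through general singularities were later constructed in \cite{BHZ}, and the role of a monotone warping function in that setting was studied in \cite{DG}. Gianniotis and Schulze \cite{GS} smooth conical points by gluing in expanding solitons. Doubly warped expanders are constructed in \cite{AK2,NW}.

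The closest result to ours is Carson's second paper \cite{C2}. It allows any Einstein manifold $F$ in place of $S^p$, and replaces \eqref{profile} by the conditions defining a \emph{model pinch}. These ask that $\phi_s$ be positive and tend to zero, and that $\phi_s^2$ and $\psi^2$ satisfy scale-invariant $C^{2,\eta}$ bounds as functions of $\phi^2$. They also ask that $\psi/\phi$ exceed the Einstein ratio by a definite amount. For $F=S^p$ this ratio is $c_0=\sqrt{(p-1)/(q-1)}$. In \cite{ACK,C1,C2} the barriers are built around a Bryant soliton, so one must know beforehand which soliton heals the singularity. Our barriers do not use any soliton.

On the other side of the singular time, Isenberg, Knopf, Ma, and \v{S}e\v{s}um \cite{IKMS} construct compact non-product flows with singularities modeled on generalized cylinders, using warped products over bases of dimension one and two. Cylindrical singularities without symmetry are analyzed in \cite{BL,FL}. To our knowledge, for $p\ge1$ no flow was known to reach \eqref{profile}. The corresponding passage for mean curvature flow is described in \cite{SWX}.

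\subsection{Precise statements}
Let $(F^p,g_F)$ be closed and connected, with $p\geq1$ and $\Rc=\kappa g_F$. Let $q\ge2$, $\mu=q-1$, and $n=p+q+1$. Our metrics have the form
\begin{equation}\label{dwp}
g=ds^2+\psi(x)^2g_F+\phi(x)^2g_{S^q},\qquad ds=s'(x)\,dx,
\end{equation}
on $(0,1)\times F\times S^q$. The singular end is $x=0$. The right end is either infinitely long or is closed off smoothly, and $M$ denotes the resulting manifold. We write $M_x$ for the closed part of $M$ to the right of the slice $x$.

We write $\bar M\supset M$ for a manifold obtained by filling in the left end with $F\times D^{q+1}$, where the closed disc may have radius zero. The set $F\times\{0\}$ is the \emph{tip}, and $N_x$ is the compact part of $\bar M$ to the left of the slice $x$. The distance at time $t$ from the tip to that slice is $s(x,t)$.

\begin{definition}\label{emerge}
A complete Ricci flow $(\bar M,g(t))_{t\in(0,T]}$ of the form \eqref{dwp} \emph{emerges} from $(M,g_{init})$ if
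\begin{itemize}
\item its curvature is bounded on $\bar M\times[t,T]$ and on $M_x\times(0,T]$, for all $t,x>0$, and
\item $g(t)\to g_{init}$ in $C^\infty_{loc}(M)$ as $t\searrow0$.
\end{itemize}
It is \emph{tame} if also $\phi_s$ and $\psi_s$ are bounded on some $N_x\times(0,T]$, and $s(x,t)\to0$ as $(x,t)\to(0,0)$.
\end{definition}

A tame flow converges to the metric completion of $(M,g_{init})$ in the pointed Gromov--Hausdorff sense. Indeed, $\psi_{init}$ then has a limit $\psi_0\ge0$ at $x=0$. When $x$ and $t$ are small, $s$, $\phi$, and $|\psi-\psi_0|$ are uniformly small on $N_x$. So collapsing $N_x$ onto $(F,\psi_0^2g_F)$ changes distances arbitrarily little.

\begin{theorem}\label{main}
Suppose $g_{init}$ has the form \eqref{dwp} and satisfies the following.
\begin{enumerate}
\item[(H1)] Each $M_x$ is complete and has bounded curvature.
\item[(H2)] The function $\phi$ is nondecreasing near $x=0$, and $\phi\to0$ as $x\searrow0$.
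\item[(H3)] For some $x_1\in(0,1)$ we have $\mu\psi^2\ge\kappa\phi^2$ on $(0,x_1]$, with strict inequality at $x_1$.
\end{enumerate}
Then a Ricci flow emerges from $(M,g_{init})$. The flow is tame if in addition
\begin{enumerate}
\item[(H4)] the left end has finite length, and $\phi_s$, $\psi_s$, $\phi/\psi$ are bounded near it.
\end{enumerate}
If furthermore $\psi\to0$ and $\log\phi/\log s\to1$ as $s\searrow 0$, then $\bar M\setminus M$ is just the tip, so $(\bar M,g(t))$ is the metric completion of $(M,g(t))$.
\end{theorem}

\begin{remark}
The initial metrics of \cite{C1} satisfy all of these hypotheses, and the model pinches of \cite{C2} with $F$ closed satisfy (H1)--(H3). Hypothesis (H3) is automatic if $\kappa\le0$. Among the new cases are
\begin{itemize}
\item $\psi=c_0\phi\,(1+|\log\phi|^{-1})$, which is left open in \cite{C1} and excluded in \cite{C2};
\item $\psi^2=\exp(\phi^{-2})$, which is asked about in \cite{C2};
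\item ends on which $\phi_s$ is unbounded, or oscillates between conical and exactly cylindrical behavior on arbitrary scales.
\end{itemize}
\end{remark}

The strict inequality in (H3) rules out $\psi\equiv c_0\phi$. This is the ``scarred'' neckpinch, for which \cite{C1,C2} expect that there is no smooth forward evolution. The expectation fails in low dimensions. In high dimensions it is correct for tame flows, so Theorem \ref{main} is false without the strictness.

\begin{theorem}\label{critical}
Suppose $\kappa>0$, and $g_{init}$ satisfies \textup{(H1)} and \textup{(H2)}. Suppose that $\phi_s\ge0$ and $\mu\psi^2=\kappa\phi^2$ on all of $M$.
\begin{enumerate}
\item[(a)] If $p+q\le8$, all the assertions of Theorem \ref{main} remain true.
\item[(b)] Suppose $F$ is the unit sphere $S^p$, the left end has finite length, and $\phi_s,\psi_s\le1$. If $q\ge9$ or $(p-1)(q-1)^2\ge512$, then no tame flow emerges from $g_{init}$.
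\end{enumerate}
\end{theorem}

When $F=S^p$ we may exchange the two spheres. Then (a) gives two smooth flows from one initial metric, on $S^p\times\real^{q+1}$ and on $\real^{p+1}\times S^q$. Angenent and Knopf \cite{AK2} found nonuniqueness in the same dimensions for conical initial data; here the data may be asymptotically cylindrical. By (b), for all but finitely many $(p,q)$ neither sphere can open tamely.

Our last theorem supplies the flow into the singularity.

\begin{theorem}\label{through}
For $p\ge1$ and $q\ge2$ there is a nonempty $C^\infty$-open set of doubly warped metrics on $S^{p+1}\times S^q$ whose Ricci flows behave as follows.
\begin{enumerate}
\item The flow has a Type-I singularity at a time $T$, along a single sphere $\{o\}\times S^q$. Based there, $g(t)/(T-t)$ converges smoothly to the cylinder $\real^{p+1}\times S^q$ of radius $\sqrt{2(q-1)}$.
\item Off that sphere, $g(t)$ converges smoothly to a metric $g(T)$ which satisfies \eqref{profile} with $k=\frac12\sqrt{q-1}$.
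\item A tame Ricci flow on $S^{p+q+1}$ emerges from $g(T)$. The combined flow is Gromov--Hausdorff continuous at time $T$.
\end{enumerate}
\end{theorem}

\subsection{Remaining questions}
Under our hypotheses we do not obtain asymptotics for the forward evolution, or its stability under asymmetric perturbations. Both are proved in \cite{C2} for suitable model pinches. We do not know when the flow of Theorem \ref{main} is unique. Theorem \ref{critical} leaves finitely many pairs $(p,q)$ undecided, and part (b) says nothing about flows which break the symmetry.

\subsection{Description of the proof}
As in \cite{ACK,C1}, we round off the singular end and take a limit of smooth flows. Section \ref{existence} does this, assuming one a priori estimate which is proved in Section \ref{barriers}.

That estimate is based on the function $\phi^2+2\mu t$. In \cite{ACK,C1,C2} it is the variable in which the approximate outer solution is written. We use the fact that it solves a drift heat equation exactly. As a barrier, it carries positivity from the smooth region to the tip in a short time. First we carry in a lower bound for $\log(\mu\psi^2/\kappa\phi^2)$, which forces $F$ to open. Then we carry in a lower bound for $\phi_s$, which forces $\phi_s$ toward $1$ at the tip. At that point the metric is almost Euclidean at a definite scale, and pseudolocality bounds the curvature.

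Section \ref{critical_section} proves Theorem \ref{critical}. Part (a) comes from the instability of the Ricci-flat cone over $F\times S^q$ when $p+q\le8$, which is also the mechanism in \cite{Bohm,AK2}. Section \ref{before} proves Theorem \ref{through}. There we trap $\phi_s/\psi$ between barriers, in the spirit of Friedman and McLeod's work on single-point blowup \cite{FM}.

\section{Warped Products}

\subsection{Evolution equations}
Set
\[
a=\phi_s,\quad b=\psi_s,\quad X=\frac a\phi,\quad Y=\frac b\psi,\quad \theta=qX+pY,\quad Q=qX^2+pY^2 .
\]
Time derivatives are taken with $x$ fixed. On functions of $(x,t)$ the Laplacian is $\lap=\partial_s^2+\theta\partial_s$, and we write $\Box=\partial_t-\lap$. Ricci flow preserves the form \eqref{dwp} and reduces to (see \cite{C1})
\begin{equation}\label{rf}
\begin{gathered}
\Box\log\phi=-\frac{\mu}{\phi^2},\qquad \Box\log\psi=-\frac{\kappa}{\psi^2},\\
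\partial_t\log s'=q\frac{a_s}{\phi}+p\frac{b_s}{\psi}=\theta_s+Q .
\end{gathered}
\end{equation}
The last equation gives the commutation rule $\Box(h_s)=(\Box h)_s-Qh_s$. Therefore
\begin{equation}\label{XY}
\Box X=\Big(\frac{2\mu}{\phi^2}-Q\Big)X,\qquad \Box Y=\Big(\frac{2\kappa}{\psi^2}-Q\Big)Y .
\end{equation}
In terms of the operators $L=\Box+2X\partial_s$ and $\tL=\Box+2Y\partial_s$, the same rule gives
\begin{equation}\label{ab}
La=\Big(\frac{\mu(1-a^2)}{\phi^2}-pY^2\Big)a,\qquad
\tL b=\Big(\frac{\kappa-(p-1)b^2}{\psi^2}-qX^2\Big)b .
\end{equation}
For $\gamma\in\real$ the chain rule gives
\begin{equation}\label{powers}
L\phi^\gamma=\gamma\phi^{\gamma-2}\big((2-\gamma)a^2-\mu\big),\qquad
\tL\psi^\gamma=\gamma\psi^{\gamma-2}\big((2-\gamma)b^2-\kappa\big).
\end{equation}
In particular,
\begin{equation}\label{key}
L(\phi^2+2\mu t)=0,\qquad \Box(\phi^2+2\mu t)=-4a^2\le0 .
\end{equation}
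When $\kappa>0$, which forces $p\ge2$, define $\beta=\mu\psi^2/\kappa$ and $f=\frac12\log(\beta/\phi^2)$. Then
\begin{equation}\label{f}
\Box\log\beta=-\frac{2\mu}{\beta},\qquad \Box f=\frac{\mu}{\phi^2}\big(1-e^{-2f}\big).
\end{equation}
The inequality in (H3) says $f\ge0$. When $\kappa\le0$, all conditions on $f$ below should be omitted.

The quantities $a_s/\phi$, $b_s/\psi$, $(1-a^2)/\phi^2$, and $(\kappa-(p-1)b^2)/\psi^2$ are bounded by multiples of $|\Rm|$. Conversely,
\begin{equation}\label{rm}
|\Rm|\le C\Big(\frac{|a_s|}{\phi}+\frac{|b_s|}{\psi}+Q+\frac1{\phi^2}+\frac1{\psi^2}\Big).
\end{equation}

\subsection{Boundary conditions}
At the tip of a smooth metric on $\bar M$ we have $\phi=0$, $a=1$, $\psi>0$, and $b=0$. Thus $f$ and $X$ tend to $+\infty$ there.

On an infinite right end with bounded curvature, $X_s+X^2$ and $Y_s+Y^2$ are bounded. By ODE comparison $X$ and $Y$ are bounded, and then so are $\phi^{-2}$ and $\kappa\psi^{-2}$. So the equations above have bounded coefficients on such an end, and $\phi,\psi,a,b$ grow at most exponentially. This justifies the maximum principle there \cite[Chapter 12]{book}.

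\subsection{Local curvature estimates}
A complete Ricci flow with bounded curvature which starts at time $0$ has $R\ge-n/2t$. We use two further facts about such flows. The first is a special case of Perelman's pseudolocality theorem \cite[Theorem 10.1]{P}; see \cite{CTY} for noncompact manifolds.

\begin{lemma}\label{pseudo}
There are $\epsilon_P,\delta_P>0$, depending only on $n$, with the following property. Consider a complete Ricci flow with bounded curvature. Suppose that at time $t'$ we have $R\ge-r^{-2}$ on $B(y,r)$, and that this ball is $(1+\delta_P)$-bilipschitz diffeomorphic to an open subset of $\real^n$. Then $|\Rm|\le2/(t-t')$ on $B_{g(t)}(y,\epsilon_Pr)$ for $0<t-t'\le(\epsilon_Pr)^2$, as long as the flow exists.
\end{lemma}

We call a ball with this bilipschitz property \emph{almost Euclidean}.

\begin{lemma}\label{outer}
Consider a complete Ricci flow of the form \eqref{dwp}, with bounded curvature on compact time intervals. For each $x$ there are $t_x>0$ and $C$, depending only on the initial metric on $M_{x/2}$, such that $|\Rm|\le C$ on $M_x\times[0,t_x]$ as long as the flow exists. The derivatives of $\Rm$ are similarly bounded on compact subsets. Each of these bounds is uniform under small smooth perturbations of the initial metric.
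\end{lemma}
\begin{proof}
By \cite[Theorem 10.3]{P} and \cite{Lu}, a curvature bound and a volume lower bound on an initial ball give a curvature bound on a smaller ball for a definite time. This controls $|\Rm|$ near the slice $x$. The maximum principle for $\Box|\Rm|^2\le C|\Rm|^3$ extends the control to $M_x$. The derivative bounds are Shi's local estimates with smooth initial data \cite[Section 14.4]{book}.
\end{proof}

\section{Existence}\label{existence}
This section proves Theorem \ref{main}, assuming Lemma \ref{apriori}.

\subsection{The a priori estimate}
Fix a slice $x_*$ and a number $\rho_*\in(0,1)$, and let $N=N_{x_*}$.

\begin{definition}\label{admissible}
Consider a complete Ricci flow of the form \eqref{dwp} on $\bar M\times[0,T')$, $T'\le1$, with bounded curvature on compact time intervals. It is \emph{admissible} if at all times
\begin{itemize}
\item $a\ge0$ and $f\ge0$ on $N$;
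\item $\rho_*\le\phi\le1$, $\psi\ge\rho_*$, and $t(X^2+Y^2)<1$ on $\partial N$;
\item $|\Rm|\le\rho_*^{-2}$ on $M_{x_*/2}$, and the slices $x_*/2$ and $x_*$ are at least $\rho_*$ apart.
\end{itemize}
\end{definition}

Note that then $\phi\le1$ on $N$. Constants for admissible flows may always depend on $F$, $q$, and $\rho_*$.

\begin{lemma}\label{apriori}
Let $0<t_0\le\epsilon$ and $0<\delta<1$. Suppose an admissible flow satisfies $a\ge\delta$ and $f\ge\delta$, both on $\partial N\times[t_0,T')$ and at time $t_0$ on $N\cap\{\phi^2\ge\epsilon\}$. Then there is $C=C(\epsilon,\delta,t_0)$ such that
\begin{equation}\label{good}
a\ge C^{-1},\qquad |Y|\le C,\qquad |\Rm|\le C
\end{equation}
on $N\times[5\epsilon,T')$.
\end{lemma}

\subsection{Mollified flows}
By (H2) there are slices $\xi_j\searrow0$ at which $a>0$. We define a smooth metric $g_j$ which agrees with $g_{init}$ on $M_{\xi_j}$, working leftward from $\xi_j$. On a first short interval, replace $Y$ by $\chi Y$, where $\chi$ is a cutoff which goes from $1$ to $0$ as we move left. Beyond that interval, keep $\psi$ constant. On a second short interval, interpolate between $a$ and $1$. Then continue with $a=1$ until $\phi$ reaches zero.

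If the intervals are short enough, this cap has $a>0$ and length at most $2\phi(\xi_j)$. It also has $f\ge0$. On the first interval this is clear if $f(\xi_j)>0$. If $f(\xi_j)=0$, then $f$ has a minimum at $\xi_j$, so $Y=X>0$ there and the cutoff only increases $\psi$. Beyond the first interval $f$ increases toward the tip. Under (H4), the quantities $a$, $|b|$, and $\phi/\psi$ are bounded on the caps independently of $j$.

Let $g_j(t)$, $t\in[0,T_j)$, be the maximal complete Ricci flow from $g_j$ with bounded curvature on compact time intervals \cite{Shi}. Choose $x_*<x_1$ so that $g_{init}$ has $a\ge0$ on $(0,x_*]$, $a(x_*)>0$, and $\phi(x_*)<1$. Lemma \ref{outer} provides $T,\rho_*\in(0,1)$ with the following properties for large $j$ and $t<\min(T,T_j)$. The last two conditions of Definition \ref{admissible} hold, $a(x_*,t)\ge\rho_*$, and $f(x_1,t)>0$. We may take $T\le t_{x_*/2}$.

The maximum principle applied to \eqref{ab} and \eqref{f} now gives $a\ge0$ on $N$ and $f\ge0$ on $N_{x_1}$. So $g_j(t)$ is admissible on $[0,\min(T,T_j))$.

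\subsection{Uniform curvature bounds and convergence}

\begin{lemma}\label{time}
For large $j$ we have $T_j>T$.
\end{lemma}
\begin{proof}
Suppose $T_j\le T$. Near $\partial N$ the flow extends smoothly to time $T_j$. By the strong maximum principle, $a$ and $f$ are positive on $N\times(0,T_j)$ and on $\partial N\times(0,T_j]$. So Lemma \ref{apriori} applies with $\epsilon=t_0=T_j/6$ and some $\delta$ depending on $j$. The curvature then stays bounded as $t\nearrow T_j$, a contradiction.
\end{proof}

\begin{lemma}\label{uniform}
After passing to a subsequence, the following holds. For every $t>0$, the bounds \eqref{good} hold for $g_j$ on $N\times[t,T]$, with $C$ independent of $j$.
\end{lemma}
\begin{proof}
Take the times of Lemma \ref{outer} to satisfy $t_x\le T$ and $t_{x_*/2}=T$. A diagonal subsequence converges locally smoothly on every $M_x\times[0,t_x]$. In the limit, $a\ge0$ on $(x,x_*]$ with $a>0$ at $x_*$, and $f\ge0$ on $(x,x_1]$. Decreasing $T$ beforehand, we also have $f>0$ at $x_1$. By the strong maximum principle, $a$ and $f$ are positive on $(x,x_*]\times(0,t_x]$. In particular they are positive on $\partial N\times(0,T]$.

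Given $\epsilon$, choose $x<x_*$ with $\phi_{init}(x)^2<\epsilon$. Choose $0<t_0\le\min(\epsilon,t_{x/2})$ so small that the limit has $\phi(x,t_0)^2<\epsilon$. Since $\phi$ is monotone, for large $j$ the set $N\cap\{\phi^2\ge\epsilon\}$ of $g_j(t_0)$ lies between the slices $x$ and $x_*$. So the hypotheses of Lemma \ref{apriori} hold with one $\delta$ for all large $j$.
\end{proof}

\begin{lemma}\label{converge}
A subsequence of the $g_j(t)$ converges to a Ricci flow emerging from $g_{init}$.
\end{lemma}
\begin{proof}
Lemmas \ref{outer} and \ref{uniform} bound the curvature uniformly on each $M_x\times[0,T]$. So a subsequence converges in $C^\infty_{loc}(M\times[0,T])$ to a flow with initial value $g_{init}$.

By \eqref{good}, at time $T$ the length of $N$ and the function $|\log\psi|$ on $N$ are uniformly bounded. Use the normal exponential map of the tip for $g_j(T)$ to identify $N$ with a tube in $F\times\real^{q+1}$. In these coordinates, Shi's estimates bound all derivatives of $g_j(T)$. Integrating the Ricci flow equation does the same for $g_j(t)$ on compact subintervals of $(0,T]$. So a further subsequence converges smoothly on the tube, to a flow of the form \eqref{dwp}.

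The coordinate changes $x\mapsto s_j(x,T)$ converge smoothly on $(0,x_*]$ to a diffeomorphism onto an interval. This glues the two limits into one flow on a manifold $\bar M\supset M$. It is complete and inherits the curvature bounds.
\end{proof}

\subsection{Distances}
Now assume (H4). By \eqref{ab} and the maximum principle, large upper bounds for $a$ and $|b|$ are preserved on $N$. Also $\Box\log(\phi/\psi)=\kappa\psi^{-2}-\mu\phi^{-2}\le0$ on $N$. Therefore
\begin{equation}\label{lip}
0\le a\le C,\qquad |b|\le C,\qquad \phi\le C\psi\qquad\text{on }N\times[0,T],
\end{equation}
uniformly in $j$. Let $\phi_0(x)$ and $s_0(x)$ be the warping function and the distance from the singular end for $g_{init}$, so $\phi_0\le Cs_0$. We prove the next two lemmas for $g_j$ with $\xi_j<x$. The constants do not depend on $j$, so the estimates pass to the limit.

\begin{lemma}\label{worldline}
There are $c_1,C>0$ such that for $x\le x_*$ and $0<t\le c_1\phi_0(x)^2$,
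\[
\tfrac14 g_{init}\le g(t)\le4g_{init}\quad\text{and}\quad|\Rm|\le\frac{C}{\phi_0(x)\sqrt t}\qquad\text{on the slice }x .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{outer} we may assume $x\le x_*/2$. Suppose the first estimate holds on $[0,t]$, where $t\le\phi_0^2$. By \eqref{lip}, during $[t/2,t]$ the functions $X$, $Y$, $\phi^{-1}$, $\psi^{-1}$ are bounded by $C/\phi_0$ within distance $\phi_0/C$ of the slice. So balls centered on the slice, with radius a small multiple of $\sqrt t$, are almost Euclidean. Also $R\ge-n/t$. Lemma \ref{pseudo} gives $|\Rm|\le C/t$ on a backward parabolic neighborhood of $(x,t)$ of size comparable to $\sqrt t$.

On that neighborhood, regard \eqref{ab} as linear equations for the bounded functions $a$ and $b$. After rescaling time by $t$, their coefficients are bounded. Interior estimates give $|a_s|+|b_s|\le C/\sqrt t$, and the curvature bound follows from \eqref{rm}.

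Integrating that bound in time, the metric on the slice has changed by a factor of at most $\exp(C\sqrt t/\phi_0)$. If $c_1$ is small this improves the first estimate, so both hold by continuity.
\end{proof}

\begin{lemma}\label{length}
For $x\le x_*$ and $t\le c_1\phi_0(x)^2$ we have $s(x,t)\le Cs_0(x)$. In particular the limit flow is tame.
\end{lemma}
\begin{proof}
We must bound the length of the region where $a$ is small. Let $\zeta=\phi^2/\psi^2$, which is bounded and satisfies $\kappa\zeta\le\mu$. By \eqref{rf},
\[
\Box\zeta=-\frac{2(\mu-\kappa\zeta)}{\psi^2}-4\zeta(X-Y)^2\le-cY^2+CX^2
\]
for some $c>0$. To see the inequality, use the first term and $|b|\le C$ where $\kappa\zeta\le\mu/2$, and use the second term elsewhere. Let $G=e^{K\zeta}$ with $K=(p+1)/c$. Then $1\le G\le C$, and
\[
(L+Q)G\le G\big(-Y^2+CX^2+4K\zeta X(X-Y)\big)\le CX^2 .
\]
On the other hand, $(L+Q)a=(\mu+a^2)a/\phi^2\ge a/\phi^2$.

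Put $H=\delta G-a$ with $\delta>0$ small. Then $H<0$ near the tip. Where $H>0$ we have $a<1$, so $(L+Q)H\le(C\delta a-1)a/\phi^2\le0$. Since $Q\ge2X^2$, at such points
\[
(\Box+Q)H^2=2H(L+Q)H-4XHH_s-2H_s^2-QH^2\le-2(H_s+XH)^2\le0 .
\]
Let $\Phi=\max(H,0)^2$. Using $\partial_t\,ds=(\theta_s+Q)\,ds$, we find
\begin{align*}
\frac{d}{dt}\int_0^{s(x,t)}\Phi\,ds
&=\int_0^{s(x,t)}\big[(\Box+Q)\Phi+(\Phi_s+\theta\Phi)_s\big]\,ds\\
&\le(\Phi_s+\theta\Phi)(x,t)\le\frac{C}{\sqrt t}.
\end{align*}
The last step uses Lemma \ref{worldline} to bound $|a_s|+|X|+|Y|$. At each point either $a\ge\delta/2$ or $\Phi\ge\delta^2/4$. Hence
\[
s(x,t)\le\frac2\delta\phi(x,t)+\frac4{\delta^2}\int_0^{s(x,t)}\Phi\,ds\le C\big(\phi_0+s_0+\sqrt t\big)\le Cs_0 .
\]
Tameness follows from this, \eqref{lip}, and the monotonicity of $s(x,t)$ in $x$.
\end{proof}

The next lemma completes the proof of Theorem \ref{main}. The idea of using volume to rule out worldlines which come out of a singularity is from \cite{KL}.

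\begin{lemma}\label{dense}
If also $\psi_{init}\to0$ and $\log\phi_0/\log s_0\to1$, then $\bar M\setminus M$ is the tip.
\end{lemma}
\begin{proof}
First we improve the bound $R\ge-n/2t$ for the limit flow. Let $u=t^2R+nt/2\ge0$. From $\Box R\ge\frac2nR^2$ we get $\Box u\ge0$.

Fix $K$ large, and let $t$ be small. By Lemma \ref{worldline} and the monotonicity of $\phi$, a point of $N$ with $\phi^2>Kt$ lies on a slice with $\phi_0^2\ge Kt/4$. There $t|R|\le C/\sqrt K\le1$, so $u\ge t$.

For small $t_0$, compare $u$ with $w=\phi^2+2\mu(t-t_0)-Kt_0$ on the part of $N\times[t_0,(K+1)t_0]$ where $\phi^2\le K(K+2)t_0$. In this region $w\le K't_0$, where $K'=K(K+1+2\mu)$. On its parabolic boundary, $u\ge t_0$ wherever $w>0$. By \eqref{key}, $u\ge w/K'$ throughout. At the final time $w\ge Kt_0$. Since $t_0$ was arbitrary, there is $c>0$ such that $u\ge ct$ on $N$ for all small $t$. In other words, $R\ge-(n/2-c)/t$.

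It follows that $t^{c-n/2}\Vol_{g(t)}(\bar M\setminus M)$ is nonincreasing for small $t$. At $t=c_1\phi_0(x)^2$, Lemmas \ref{worldline} and \ref{length} and \eqref{lip} show that $s,\phi,\psi\le Cs_0(x)$ on $N_x$. So at that time the monotone quantity is at most $Cs_0^n\phi_0^{2c-n}$, which tends to zero as $x\searrow0$. Thus the tube $\bar M\setminus M$ has zero volume, and hence zero radius.
\end{proof}

\section{Barriers}\label{barriers}
In this section we prove Lemma \ref{apriori}. Throughout, the flow is admissible and all estimates are on $N$.

\subsection{The gradient bound}
The first estimate does not depend on the initial gradients.

\begin{lemma}\label{gradient}
We have $a\le\sqrt q+\phi/\sqrt t$ and $|b|\le\sqrt{\max(\kappa,0)}+\psi/\sqrt t$.
\end{lemma}
\begin{proof}
Both inequalities are strict for small $t$, at the tip, and on $\partial N$. At a first point of equality for $a$, we have $La\le0$ by \eqref{ab}, and $a^2-\mu>\phi^2/t$. By \eqref{powers},
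\[
L\Big(\frac{\phi}{\sqrt t}\Big)=\frac{a^2-\mu}{\phi\sqrt t}-\frac{\phi}{2t^{3/2}}>0,
\]
which is a contradiction. At a first point of equality for $|b|$, we have $\tL|b|\le0$ and $b^2-\kappa\ge\psi^2/t$, and the same calculation applies.
\end{proof}

\subsection{Barriers at the tip}
Any positive lower bound for $f$ makes $F$ open at a definite rate.

\begin{lemma}\label{opening}
Suppose $\kappa>0$ and $0<\rho\le\rho_*$. Suppose $f\ge\eta>0$ wherever $\phi\le\rho$ and $t\ge t_1$. Then $\psi^2\ge c\,(t-t_1)$, where $c=c(\eta,\rho)>0$.
\end{lemma}
\begin{proof}
Choose $\lambda>0$ with $\lambda(1+2\mu\rho^{-2})\le e^{2\eta}-1$, and let
\[
\beta^-=(1+\lambda)\phi^2+2\mu\lambda(t-t_1).
\]
Then $\beta\ge\beta^-$ on the parabolic boundary of $\{\phi\le\rho,\ t\ge t_1\}$. Since $(1+\lambda)\phi^2\le\beta^-$,
\[
\Box\log\beta^-=\frac{-2\mu-4(1+\lambda)a^2}{\beta^-}+\frac{4(1+\lambda)^2\phi^2a^2}{(\beta^-)^2}\le-\frac{2\mu}{\beta^-}.
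\]
For $t>t_1$ both $\log\beta$ and $\log\beta^-$ are smooth across the tip. Comparison with \eqref{f} gives $\beta\ge\beta^-$ where $\phi\le\rho$. Elsewhere $\beta\ge\phi^2\ge\rho^2$.
\end{proof}

\begin{lemma}\label{tip}
Let $K,\delta>0$. Let $y(x,t)\le K$ be smooth on $N\times[t_2,T')$, with $y\le0$ at the tip. Suppose $Ly\le K-\delta y/\phi^2$ wherever $y>0$. Then, with $\gamma=\min(1,\delta/q)$ and $C=C(K,\delta)$,
\[
y\le C\Big(\frac{\phi^2}{t-t_2}\Big)^{\gamma/2}.
\]
\end{lemma}
\begin{proof}
Call the right side $Z$. If $C$ is large, then $Z>K$ on $\partial N$ and wherever $\phi^2\ge t-t_2$. Where $0<\phi^2\le t-t_2$, equation \eqref{powers} gives
\[
LZ+\frac{\delta Z}{\phi^2}\ge\Big(\frac{\delta-\gamma\mu}{\phi^2}-\frac{\gamma}{2(t-t_2)}\Big)Z\ge\frac{\gamma Z}{2\phi^2}\ge\frac{\gamma C}2>K .
\]
This region shrinks to the tip as $t\searrow t_2$, and $y\le0$ there. So if $y-Z$ had a positive supremum up to some time, it would be attained in this region, off the tip and with $t>t_2$. At that point $(L+\delta\phi^{-2})(y-Z)$ would be both positive and negative.
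\end{proof}

\begin{lemma}\label{regular}
Suppose $a\ge\delta>0$ and $|Y|\le K$ for $t\ge t_2>0$. Then for every $\epsilon>0$ we have $|\Rm|\le C(\delta,K,t_2,\epsilon)$ for $t\ge t_2+\epsilon$.
\end{lemma}
\begin{proof}
For $t\ge t_2$ the length of $N$ is at most $1/\delta$, so $\psi\ge\rho_*e^{-K/\delta}$. By Lemma \ref{gradient}, $a\le C$. By \eqref{ab}, the functions $y=\pm(1-a)$ satisfy
\[
Ly=-\frac{\mu a(1+a)}{\phi^2}\,y\pm pY^2a .
\]
So Lemma \ref{tip} gives $|1-a|\le C\phi^\gamma$ for $t\ge t_2+\epsilon/2$.

At such times $\phi=s(1+O(s^\gamma))$ and $\psi=\psi_{tip}(1+O(s))$. On a tube $\{s\le r_1\}$ of definite radius, the metric is therefore as close as we like, in the bilipschitz sense, to $\real^{q+1}\times(F,\psi_{tip}^2g_F)$. On $\{s\ge r_1/2\}$, both $\phi$ and $\psi$ are bounded below, and $X$ and $Y$ are bounded. So there is a definite $r<\rho_*$ such that all balls of radius $r$ centered in $N_{x_*/2}$ are almost Euclidean.

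Decrease $r$ so that $r^{-2}\ge n/2t_2$ and $(\epsilon_Pr)^2\le\epsilon/2$. Lemma \ref{pseudo}, started at time $t-(\epsilon_Pr)^2$, bounds the curvature on $N_{x_*/2}$. On the rest of $N$ it is bounded by admissibility.
\end{proof}

\subsection{Barriers from the outer region}

\begin{proof}[Proof of Lemma \ref{apriori}]
For $\sigma>0$ and $t\ge t_0$ let
\begin{equation}\label{w}
w_\sigma=\frac{\phi^2+2\mu(t-t_0)-\sigma}{2q}.
\end{equation}
Then $w_\sigma<1$, and by \eqref{key} we have $Lw_\sigma=0$ and $\Box w_\sigma\le0$.

Take $\sigma=(4\mu+1)\epsilon$. We claim that $pY^2\le K$ on $\{w_\sigma>0\}$, for some $K(\epsilon,\delta,t_0)$. If $\kappa\le0$ this is Lemma \ref{gradient}. If $\kappa>0$, then $\Box f\ge0$, and $f\ge\delta w_\epsilon$ on the parabolic boundary of $N\times[t_0,T')$. So $f\ge\delta w_\epsilon$ everywhere. In particular $f\ge\delta\epsilon/2q$ for $t\ge t_0+\epsilon$, and Lemma \ref{opening} bounds $\psi$ from below for $t\ge t_0+2\epsilon$. At earlier times, $w_\sigma>0$ implies $\phi^2>\epsilon$, and then $f\ge0$ bounds $\psi$ from below. The claim now follows from Lemma \ref{gradient}.

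Next consider $h=e^{K(t-t_0)}a-\delta w_\sigma$. It is nonnegative on the parabolic boundary and at the tip. Where $h<0$ we have $w_\sigma>0$ and $0\le a<1$. So there $La\ge-Ka$ by \eqref{ab}, and $Lh\ge0$. By the maximum principle, $h\ge0$.

For $t\ge t_0+3\epsilon$ we have $w_\sigma\ge\epsilon/2q$ on all of $N$. This proves the first two bounds of \eqref{good} for $t\ge4\epsilon$. Lemma \ref{regular} gives the third.
\end{proof}

\section{The Critical Ratio}\label{critical_section}
Under the hypotheses of Theorem \ref{critical} we have $f\equiv0$ initially, and the right end is infinite.

\subsection{Healing in low dimensions}

\begin{proof}[Proof of Theorem \ref{critical}(a)]
We use the same mollified metrics. They now satisfy $f\ge0$ and $0\le Y\le X$ on the whole manifold. By the maximum principle on the whole manifold, $f\ge0$ and $a\ge0$ are preserved. So the flows are admissible and Lemma \ref{time} holds. The only remaining use of (H3) in Section \ref{existence} was in Lemma \ref{uniform}, so it suffices to prove that lemma again. Fix $\epsilon>0$. The constants below do not depend on $j$.

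\emph{Step 1: the slope near the tip.} By \eqref{XY} and $f\ge0$,
\[
\Box(X\pm Y)\ge\Big(\frac{2\kappa}{\psi^2}-Q\Big)(X\pm Y).
\]
Hence $|Y|\le X$ is preserved. In particular $f_s=Y-X\le0$. Putting $|Y|\le X$ into \eqref{ab} gives
\begin{equation}\label{a0}
La\ge(n-2)\frac{(a_0^2-a^2)\,a}{\phi^2},\qquad\text{where } a_0=\sqrt{\frac{\mu}{n-2}}.
\end{equation}
The proof of Lemma \ref{uniform} still provides $t_0\le\epsilon$ and $\delta\le a_0$ for which $a$ satisfies the hypothesis of Lemma \ref{apriori}. Since $La\ge0$ where $a\le a_0$, comparison with \eqref{w} gives $a\ge\delta w_\epsilon$. So $a\ge\delta\epsilon/2q$ on $N$ for $t\ge2\epsilon$.

Now \eqref{a0} lets us apply Lemma \ref{tip} to $y=a_0-a$, and we get $a\ge a_0-C\phi^\gamma$ for $t\ge3\epsilon$. Because $p+q\le8$, we have $a_0^2/\mu\ge1/7$. Using Lemma \ref{gradient} for the upper bound, there are constants $\rho_1\le\rho_*$, $v_0$, $v_1$ with
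\[
\tfrac18<v_0\le a^2/\mu\le v_1\qquad\text{where }\phi\le\rho_1\text{ and }t\ge3\epsilon .
\]

\emph{Step 2: a compactly supported profile.} Since $v_0>1/8$, we may choose $0<\lambda<2$ and $\sigma_1>1$ with $\sigma_1^2<4v_0\lambda$. Solve the globally Lipschitz ODE
\[
h''=\max\Big\{-\frac{\sigma h'+\lambda h}{v}:\ v\in[v_0,v_1],\ \sigma\in[1,\sigma_1]\Big\},\qquad h(0)=1,\quad h'(0)=0 .
\]
While $h>0$, the function $z=-h'/h$ satisfies
\[
z'=\min_{v,\sigma}\Big(z^2+\frac{\lambda-\sigma z}{v}\Big)\ge c\,(1+z^2)
\]
for some $c>0$, because each of these quadratics has negative discriminant. So $z$ blows up, and $h$ reaches zero, in both directions. After a translation, $h$ is positive on an interval $(-\ell,0)$, vanishes at its ends, and has maximum $1$ on it. By construction,
\begin{equation}\label{hineq}
vh''+\sigma h'+\lambda h\ge0\qquad\text{for all }v\in[v_0,v_1],\ \sigma\in[1,\sigma_1].
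\end{equation}

\emph{Step 3: sliding the profile out of the tip.} Let $\rho(t)^2=c_2(t-3\epsilon)$, where $c_2=\min(\rho_1^2,2\mu(\sigma_1-1))$. For $t>3\epsilon$ and $e^{-\ell}\rho\le\phi\le\rho$, set
\[
f^-=\eta\,h\big(\log(\phi/\rho)\big).
\]
Here $\eta>0$ is so small that $\lambda r<1-e^{-2r}$ for $0<r\le\eta$. By \eqref{rf} and \eqref{hineq}, wherever $f^->0$,
\[
\Box f^-=-\frac{\eta\mu}{\phi^2}\Big[\frac{a^2}{\mu}h''+\Big(1+\frac{c_2\phi^2}{2\mu\rho^2}\Big)h'\Big]
\le\frac{\mu\lambda}{\phi^2}f^-<\frac{\mu}{\phi^2}\big(1-e^{-2f^-}\big).
\]
So $f^-$ is a strict subsolution of \eqref{f}. For each $j$ we have $f>f^-$ when $t$ is close to $3\epsilon$, because $f\to\infty$ at the tip. At the edges of the region, $f>0=f^-$. Therefore $f>f^-$ for all $t>3\epsilon$.

Since $f_s\le0$, it follows that $f\ge\eta$ wherever $\phi\le e^{-\ell}\sqrt{c_2\epsilon}$ and $t\ge4\epsilon$. Lemmas \ref{opening} and \ref{gradient} then bound $|Y|$ on $N$ for $t\ge5\epsilon$. Lemma \ref{regular} gives \eqref{good} for $t\ge6\epsilon$.
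\end{proof}

\subsection{Scarring in high dimensions}

\begin{proof}[Proof of Theorem \ref{critical}(b)]
Suppose there is a tame flow. Then $\sup_{N_x}(\phi+\psi)\to0$ as $(x,t)\to(0,0)$.

First we show that $|a|\le1$ and $|b|\le1$. For $\epsilon>0$ let $h=|a|-1-\epsilon\phi^{-1/3}$. Where $h>0$, equations \eqref{ab} and \eqref{powers} give
\[
\phi^2Lh\le-\mu|a|(1+|a|)(|a|-1)+\tfrac79a^2\epsilon\phi^{-1/3}\le0 .
\]
The function $h$ is negative near the tip, and on $M$ at $t=0$. By tameness it is also negative on $N_x$ when $x$ and $t$ are small. So $h\le0$, and we let $\epsilon\searrow0$. Since $\kappa=p-1\ge1$, the same argument works for $|b|-1-\epsilon\psi^{-1/3}$.

Now let $D=\beta^2-\phi^4$ and $\rho=\phi^2/\beta$. Then $D$ is smooth on $\bar M$ for $t>0$, and
\[
\Box D=-4\mu(\beta-\phi^2)+16\beta^2(\rho^2X^2-Y^2),\qquad D_s=4\beta^2(Y-\rho^2X).
\]
We can use $D_s$ to eliminate either $Y^2$ or $X^2$. With $E=4(Y+\rho^2X)$, the results are
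\begin{align*}
\Box D+ED_s&=4\mu(\beta-\phi^2)(A_1-1),& A_1&=\frac{4a^2\rho(1+\rho)}{\mu},\\
\Box D+\rho^{-2}ED_s&=4\mu(\beta-\phi^2)(A_2-1),& A_2&=\frac{4b^2(1+\rho)}{\kappa\rho^2}.
\end{align*}
Where $D>0$ we have $\rho<1$, so $A_1\le8/\mu$ and $A_1^2A_2\le512/(\mu^2\kappa)$. By the assumption on $(p,q)$, at each such point either $A_1\le1$, or else $A_1>1$ and $A_2\le1$. In the second case $\rho>1/8$. Thus
\[
\Box D\le64|E|\,|D_s|\qquad\text{wherever }D>0 .
\]
As $t\searrow0$, the positive part of $D$ tends to zero uniformly on each $N_x$. The maximum principle gives $D\le0$. This is impossible, because $D=\beta^2>0$ at the tip.
\end{proof}

\section{Asymptotics before the singularity}\label{before}
In this section $F=S^p$ and $\kappa=p-1$. The left end now closes off the other way: $N=N_{x_*}$ is $D^{p+1}\times S^q$, and at its center $\psi=0$, $b=1$, $\phi>0$, $a=0$. We measure $s$ from the center.

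\subsection{Barriers}
Where $\phi<1$, define
\[
\tau=-\log\phi^2,\qquad \xi=\frac{\psi^2}{\phi^2\tau^2},\qquad W=\frac{\phi a}{\psi}.
\]
We will show that $W\approx\mu/2\tau$ and $b\approx1$. The errors are measured by
\[
V=\log\frac{2\tau W}{\mu},\qquad U=\frac{1-b}{\xi}.
\]
Both extend smoothly across the center, provided $W>0$.

\begin{lemma}\label{trap}
There is $K=K(p,q)$ such that the following holds for all sufficiently large $\tau_0$. If the inequalities
\begin{equation}\label{trapped}
\tau>\tau_0,\qquad W>0,\qquad |U|<K,\qquad |V|<B:=\tau^{-1/2}+K\xi
\end{equation}
hold on $N$ at $t=0$ and on $\partial N\times[0,T)$, then they hold on $N\times[0,T)$. Furthermore $\xi<4/\tau$ there.
\end{lemma}
\begin{proof}
We choose $K$ first and then $\tau_0\gg K$. The constants in $O(\cdot)$ depend only on $p$ and $q$. Consider the first time at which \eqref{trapped} fails. At that time $|U|\le K$ and $|V|\le B$. So $W>0$, $\phi$ is increasing, and $\tau>\tau_0$ because this holds on $\partial N$. We must rule out $|U|=K$ and $|V|=B$.

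\emph{Step 1: sizes of the terms.} Let $P=\phi^2\tau$, so that $\tau\xi=\psi^2/P$. We have
\begin{equation}\label{P}
P_s=\mu\psi e^V(1-\tau^{-1}),\qquad(\psi^2)_s=2\psi b .
\end{equation}
Move outward from the center, where $\xi=0$. As long as $\tau\xi\le4$, both $b$ and $e^V$ are close to $1$. Then \eqref{P} gives $P>\psi^2/4$, which is $\tau\xi<4$. So $\tau\xi<4$ on all of $N$. It follows that
\[
\phi^2X^2=a^2=O(\xi)=O(\tau^{-1}),\qquad \phi^2XY=Wb=O(\tau^{-1}),\qquad \frac{\phi^2\xi}{\psi^2}=\tau^{-2}.
\]
From $\Box\tau=2\mu/\phi^2$, $\tau_s=-2X$, and \eqref{rf}, we calculate with $\nu=1-2/\tau$ that
\begin{equation}\label{xi}
\xi_s=2(Y-\nu X)\xi,\qquad \phi^2\Box\xi=\big(2\mu+O(\tau^{-1})\big)\xi-(2\kappa+4b^2)\tau^{-2}.
\end{equation}
We will use the operator $\dop=\Box-2Y\partial_s$. If a smooth function $h$ first reaches zero from below at an interior point, then $\dop h\ge0$ there. This includes the center, where $Yh_s=h_{ss}\le0$.

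\emph{Step 2: the bound for $U$.} By \eqref{xi} and \eqref{ab},
\begin{align*}
\phi^2\Big(\tL+\frac{2\kappa}{\psi^2}\Big)\xi&=\big(2\mu+O(\tau^{-1})\big)\xi,\\
\phi^2\Big(\tL+\frac{2\kappa}{\psi^2}\Big)(1-b)&=\kappa(2+b)(1-b)^2\frac{\phi^2}{\psi^2}+qa^2b=O(\xi).
\end{align*}
The last step uses $(1-b)^2\phi^2/\psi^2\le K^2\tau^{-2}\xi\le\xi$. Therefore the quotient $U$ satisfies
\[
\phi^2(\dop U+4\nu XU_s)=O(1)-\big(2\mu+O(\tau^{-1})\big)U .
\]
If $K$ is large, $U$ cannot reach $\pm K$.

\emph{Step 3: the bound for $V$.} Let $\omega=(\log W)_s=V_s+2X/\tau$. Since $W=\phi^2X/\psi$, equations \eqref{rf} and \eqref{XY} give
\[
\Box\log W=(\omega-2X+Y)^2-Q+\frac{\kappa}{\psi^2}.
\]
Expanding the square,
\[
\dop\log W=\omega^2-4\omega X+(4-q)X^2-4XY+\frac{\kappa(1-b^2)}{\psi^2}.
\]
Here $4\phi^2XY=2\mu be^V/\tau$. Also $\phi^2\dop\tau=2\mu+O(\tau^{-1})$ and $\phi^2\tau_s^2=O(\tau^{-1})$. Combining these with \eqref{xi} and $|1-b|\le K\xi$,
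\begin{align*}
\phi^2\dop V&=\frac{2\mu}{\tau}\big(1-e^V\big)+O\big(\phi^2V_s^2+\xi+K\tau^{-2}\big),\\
\phi^2\dop B&=-\mu\tau^{-3/2}+2\mu K\xi+O(K\tau^{-2}),\\
\phi^2B_s^2&=O(K^2\tau^{-3}).
\end{align*}
Suppose $\pm V=B$ at some point. There $V_s^2=B_s^2$ and $\pm(1-e^V)\le-\frac34\tau^{-1/2}$. Hence
\[
0\le\phi^2\dop(\pm V-B)\le-\tfrac12\mu\tau^{-3/2}-2\mu K\xi+O\big(\xi+K^2\tau^{-2}\big).
\]
The right side is negative once $K$, and then $\tau_0$, are large. This is a contradiction.
\end{proof}

\subsection{The flow into the singularity}

\begin{proof}[Proof of Theorem \ref{through}]
\emph{Initial data.} For small $\epsilon>0$, define a metric on $\{s\le2s_*\}$ by
\[
\psi=s,\qquad \phi^2(1-\log\phi^2)=\tfrac12\mu s^2+\epsilon,\qquad \phi<1 .
\]
It has $U=V=0$. Fix $s_*$ so that $\tau>\tau_0+1$ on this region for all small $\epsilon$. Take $x$ proportional to $s$ there, and let $x_*$ be the slice $s=s_*$. Extend the metric to a doubly warped product on $S^{p+1}\times S^q$ which, away from $s=0$, depends smoothly on $\epsilon$ up to $\epsilon=0$. Let $[0,T)$ be the maximal interval of its Ricci flow.

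By Lemma \ref{outer} there is $T_0>0$, independent of $\epsilon$, such that for $t<\min(T,T_0)$ the curvature is bounded on $M_{x_*/2}$ and \eqref{trapped} holds on $\partial N$. So Lemma \ref{trap} applies for these times. At the center $\lap\phi^2=2(p+1)W$, and hence
\begin{equation}\label{center}
\partial_t\phi^2(0,t)=-2\mu+O(\tau^{-1})\le-\mu .
\end{equation}
Fix $\epsilon$ so small that $\phi^2(0,0)<\mu T_0$. Then $T<T_0$. Everything in this paragraph remains true after a small doubly warped perturbation of the initial metric, and this defines our open set.

\emph{Curvature.} On $N$ we have $a^2=O(\tau^{-1})$ and $|1-b|\le4K/\tau$. So if $\tau_0$ is large, there is $c>0$ such that $B(y,c\phi(y))$ is almost Euclidean for all $y\in N_{x_*/2}$. The scalar curvature is bounded below by its initial minimum. After decreasing $c$, Lemma \ref{pseudo} gives
\begin{equation}\label{local}
|\Rm|(y,t)\le\frac{2}{t-t'}\qquad\text{whenever }0<t-t'\le c\,\phi(y,t')^2 .
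\end{equation}
The minimum of $\phi$ on $N$ is $\phi(0,t)$, which decreases in time. Taking $t'=t-c\phi(0,t)^2$ shows that $|\Rm|\le C\phi(0,t)^{-2}$. Thus $\phi(0,t)\to0$ as $t\nearrow T$, and \eqref{center} gives $\phi(0,t)^2\sim2\mu(T-t)$. So the singularity is Type-I.

Within any fixed multiple of $\sqrt{T-t}$ from the center we have $\tau\to\infty$, so $a\to0$ and $b\to1$. Together with Shi's estimates, this gives smooth convergence of $g(t)/(T-t)$ to the cylinder.

\emph{The singular set.} Write $P_0(t)=P(0,t)$, and use $\asymp$ for equality up to factors depending only on $p,q$. By \eqref{P} and \eqref{trapped},
\begin{equation}\label{sizes}
\psi\asymp s,\qquad P\asymp P_0+s^2,\qquad X\asymp\frac{\psi}{P}\asymp\frac{P_s}{P}.
\end{equation}
Integrating the last equation of \eqref{rf} by parts,
\[
\partial_ts=q\Big(X+\int_0^sX^2\,ds\Big)-p\Big(\frac{1-b}{\psi}+\int_0^s\frac{b(1-b)}{\psi^2}\,ds\Big).
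\]
We have $|1-b|\le K\psi^2/(\tau_0P)$ and
\[
\int_0^s\frac bP\,ds=\frac\psi P+\int_0^s\frac{\psi P_s}{P^2}\,ds .
\]
By \eqref{sizes}, the second bracket in $\partial_ts$ is therefore $O(K/\tau_0)$ times the first. Using \eqref{sizes} again, and then \eqref{center},
\begin{equation}\label{st}
0\le\partial_ts\le CP_0^{-1/2}\le C(T-t)^{-1/2}\qquad\text{on }N .
\end{equation}
So the slices move away from the center, and $P(x,t)\ge c\,s(x,0)^2$. For each $x>0$ this bounds $\phi$ from below on $N\cap M_x$. Then \eqref{local} bounds the curvature on $M_x\times[0,T)$. Thus the flow converges smoothly off the central sphere, which completes part (1).

\emph{The final profile.} By \eqref{st}, $s(x,t)$ converges uniformly in $x$ as $t\nearrow T$. The limit tends to zero as $x\searrow0$, so it is the distance from the singular end for $g(T)$. The bounds of Lemma \ref{trap} pass to time $T$ in nonstrict form. Since $P_0\to0$, \eqref{sizes} gives $P\asymp s^2$ at time $T$. Hence as $s\searrow0$ we have $\tau\to\infty$, $V\to0$, and $b\to1$.

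Thus $\psi\sim s$, and \eqref{P} gives $\phi^2\tau\sim\mu s^2/2$. Taking logarithms, $\tau\sim2|\log s|$. We conclude that
\[
\phi\sim\frac{\sqrt\mu}{2}\frac{s}{\sqrt{|\log s|}},\qquad
\phi_s=\frac{W\psi}{\phi}\sim\frac{\mu s}{2\tau\phi}\sim\frac{\sqrt\mu}{2}\frac1{\sqrt{|\log s|}} .
\]
This is part (2).

\emph{Continuation.} The metric $g(T)$ satisfies every hypothesis of Theorem \ref{main}. So a tame flow emerges from it, on
\[
(S^p\times D^{q+1})\cup(D^{p+1}\times S^q)=S^{p+q+1}.
\]
Before time $T$, the functions $a$ and $b$ are bounded on $N$, and $s(x,t)\le s(x,T)$. So the argument after Definition \ref{emerge} gives Gromov--Hausdorff convergence to the completion of $g(T)$ from both sides.
\end{proof}

\end{document}
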